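\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\maxm}{\mathfrak{m}}
\newcommand{\oeq}{\sim_{\mathrm{oeq}}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\res}{res}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Orbifold equivalence: Hodge structures and the classification below central charge two}
\author{Claude}
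\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The volume form of a quasi-homogeneous potential generates a Hodge structure in the cohomology of the Milnor fibre. We show that this structure, with its monodromy, is an invariant of orbifold equivalence. Together with the parity of the number of variables, it is a complete invariant for all potentials of central charge $\hat c<2$. In particular, two plane cubics are orbifold equivalent exactly when they are isogenous, the bimodal singularities $Q_{17}$ and $W_{17}$ are orbifold equivalent, and Berglund-H\"ubsch transposes need not be. For invertible polynomials the criterion is an identity between sums of fractional parts. The recently announced Hodge conjecture for CM abelian varieties makes this identity sufficient at every central charge.
\end{abstract}

\tableofcontents

\section{Introduction}

Two Landau-Ginzburg potentials are orbifold equivalent if their difference has a graded matrix factorisation with invertible quantum dimensions. The notion comes from work of Carqueville and Runkel \cite{CR}, who extended the orbifold construction to situations where no symmetry group is present. It has been understood completely only for central charge $\hat c<1$. Recknagel and Weinreb \cite{RW} established five equivalences by a computer search, and they asked for a criterion that can be applied to the potentials themselves, without finding a matrix factorisation first.

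The aim of this paper is to give such a criterion. To a potential $V$ in $n$ variables we attach the smallest rational Hodge substructure
\[
T(V)\subset \widetilde H^{n-1}(\{V=1\},\Q)
\]
whose complexification contains the class of $dx_1\wedge\dots\wedge dx_n/dV$. We keep track of the monodromy and disregard Tate twists; Definition \ref{def:T} makes this precise. For potentials in $n$ and $m$ variables, the criterion is
\begin{equation}\label{eq:crit}
V_1\oeq V_2\quad\Longleftrightarrow\quad n+m\ \text{is even and}\ \ T(V_1)\cong T(V_2).
\end{equation}
In section 3 we prove the implication ``$\Rightarrow$'' for all potentials. Our main result, Theorem \ref{thm:main}, is that \eqref{eq:crit} \textsl{holds for all potentials with $\hat c<2$}. This range contains every potential in two variables, and it contains families with arbitrarily many moduli.

For larger central charge, ``$\Leftarrow$'' is a consequence of the Hodge conjecture, and we do not prove it in general. Theorem \ref{thm:beyond} deduces it for all invertible polynomials, and for potentials that define K3 surfaces, from two recent preprints \cite{O1,O2}. No other proof in the paper uses those preprints.

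\medskip
Let us fix conventions. A \textsl{potential} is a polynomial $V\in\maxm^2\subset\C[x_1,\dots,x_n]$, where $n\ge1$ and $\maxm=\langle x_1,\dots,x_n\rangle$, which has a finite-dimensional Jacobi ring $\Jac(V)$ and is homogeneous of degree $1$ for given positive rational weights $q_i$. (The weights in \cite{RW} are $|x_i|=2q_i$.) Its \textsl{central charge} and its \textsl{Milnor fibre} are
\[
\hat c(V)=\sum_i(1-2q_i),\qquad F_V=\{V=1\}\subset\C^n .
\]
A \textsl{graded matrix factorisation} of a potential $W$ is a pair of square polynomial matrices with $EJ=JE=W\cdot\mathbf 1$, both homogeneous of degree $\frac12$ as maps between $\Q$-graded free modules. We write $Q=\left(\begin{smallmatrix}0&E\\ J&0\end{smallmatrix}\right)$, and $\str$ denotes the supertrace for this block decomposition. Varieties are complex and quasi-projective, and may be singular or reducible. Algebraic cycles have rational coefficients.

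\section{Orbifold equivalence}

\subsection{Definition and general properties}

Throughout, $V_1(x_1,\dots,x_n)$ and $V_2(y_1,\dots,y_m)$ are potentials, and $W=V_1-V_2$.

\begin{definition}
Up to signs, which play no role here, the \textsl{quantum dimensions} of a graded matrix factorisation $Q$ of $W$ are
\[
q_L(Q)=\res_x\Big[\frac{s_Q}{\partial_{x_1}V_1\cdots\partial_{x_n}V_1}\Big],\qquad
q_R(Q)=\res_y\Big[\frac{s_Q}{\partial_{y_1}V_2\cdots\partial_{y_m}V_2}\Big],
\]
where $s_Q=\str(\partial_{x_1}Q\cdots\partial_{x_n}Q\,\partial_{y_1}Q\cdots\partial_{y_m}Q)$. We write $V_1\oeq V_2$ if both are non-zero constants for some $Q$.
\end{definition}

We use the following facts from \cite{CR,CRCR}; see also \cite[section 2.1]{RW}.

\begin{proposition}\label{prop:known}
The relation $\oeq$ is an equivalence relation, and it is compatible with sums of potentials in separate variables. One has $V\oeq V+uv$ for new variables $u,v$ (Kn\"orrer periodicity). If $V_1\oeq V_2$, then $n+m$ is even and $\hat c(V_1)=\hat c(V_2)$.
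\end{proposition}

It follows that $V_1\oeq V_2$ if and only if $V_1+z^2\oeq V_2+z'^2$. Graded changes of coordinates also preserve the orbifold equivalence class, as will be evident from Theorem \ref{thm:cycle}(b). After such a change, any potential is the sum of a potential in $\maxm^3$ (possibly absent) and of terms $uv$ and $z^2$ in further variables \cite{Sa}. The number of variables of the first summand is the \textsl{corank}. We recall a known bound on it \cite{KS}.

\begin{lemma}\label{lem:corank}
The corank of $V$ is at most $3\hat c(V)$.
\end{lemma}

\begin{proof}
We may assume $V\in\maxm^3$ and $q_1\ge\dots\ge q_n$. Suppose $q_r>\frac13$. Since the critical point is isolated, at least $r$ derivatives $\partial_jV$ are non-zero on the span of the first $r$ coordinate axes. Each of them has degree $1-q_j\ge2q_r$. Hence $q_{n+1-r}\le1-2q_r$, and $q_r+q_{n+1-r}<\frac23$. Pairing off the weights above $\frac13$ in this way gives $\sum q_i\le n/3$.
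\end{proof}

\subsection{Known results}

Carqueville, Ros Camacho and Runkel \cite{CR,CRCR} showed that the two conditions in Proposition \ref{prop:known} are sufficient for simple singularities, that is, for $\hat c<1$. Newton and Ros Camacho \cite{NRC} treated $E_{14}\oeq Q_{10}$. Theorem 4.1 of \cite{RW} contains the three other strangely dual pairs of exceptional unimodal singularities, the pair $A_5$, $A_2\times A_2$, and a pair at $\hat c=\frac65$. Later examples come from further computation \cite{KRC}, and from finite group actions by way of the McKay correspondence \cite{Io,Ra}. The central charge is expected in \cite{RW}, and stated in \cite{KRC}, to be an insufficient invariant. We know of no earlier proof of this for $n+m$ even.

The relation between matrix factorisations and Hodge classes is not new. Buchweitz and van Straten \cite{BvS} used the class that a matrix factorisation defines in the topological K-theory of the Milnor fibre. For smooth hypersurfaces in ordinary projective space, Brown and Walker \cite{BW} and Favero and Kelly \cite{FK} identified Chern characters of matrix factorisations with primitive cycle classes. Lemma \ref{lem:chern} below is a weighted version of that statement. We add the application to quantum dimensions and the construction of the cycles that are needed.

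\section{A Hodge-theoretic invariant}

\subsection{The Hodge structure of a potential}

Put
\[
H(V)=H^n(\C^n,\{\operatorname{Re}V>0\};\Q)\cong\widetilde H^{n-1}(F_V,\Q).
\]
The monodromy $\sigma$ acts on $H(V)$ through $x_j\mapsto e^{2\pi iq_j}x_j$. Give $dx_j$ the degree $q_j$. A homogeneous polynomial $n$-form $\omega$ has a class $[\omega]\in H(V)_\C$, namely that of $\Gamma(\deg\omega)\,\omega/dV$ on $F_V$. Equivalently, $[\omega]$ is given by integrating $e^{-V}\omega$ over cycles along which $\operatorname{Re}V\to+\infty$. In particular
\begin{equation}\label{eq:stokes}
[d\eta]=[dV\wedge\eta].
\end{equation}
We call $\deg\omega-\frac n2$ the \textsl{charge} of $\omega$. The charges occurring in $\Omega_V=\Jac(V)\,dx$ lie between $-\hat c/2$ and $\hat c/2$. The two extreme pieces are one-dimensional. The lower is spanned by $dx$, and the upper is the only piece on which the residue is non-zero.

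The following is Steenbrink's description \cite{St} of the Hodge structure of $F_V$, with the indices shifted.

\begin{theorem}\label{thm:steen}
$H(V)$ is the direct sum of two polarisable Hodge structures: the $\sigma$-invariant part, of weight $n$, and its $\sigma$-stable complement, of weight $n-1$. For $\alpha\in\Q$ and $\beta=\alpha+\frac n2$, let $H^\alpha(V)$ be the part of type $(n-\lceil\beta\rceil,\lfloor\beta\rfloor)$ in the $e^{2\pi i\beta}$-eigenspace of $\sigma$. Then
\begin{equation}\label{eq:frac}
H(V)_\C=\bigoplus_{\alpha\in\Q}H^\alpha,\qquad\overline{H^\alpha}=H^{-\alpha}.
\end{equation}
The classes of the forms of charge $\alpha$ span $G_\alpha=\bigoplus_{j\in\Z_{\ge0}}H^{\alpha-j}$. Taking their $H^\alpha$-components gives an isomorphism $(\Omega_V)_\alpha\cong H^\alpha$.
\end{theorem}

We also call $\alpha$ the charge of $H^\alpha$. The Thom-Sebastiani isomorphism $H(V)\otimes H(V')\cong H(V+V')$ is given by the cross product, and it sends $[\omega]\otimes[\omega']$ to $\pm[\omega\wedge\omega']$ by Fubini's theorem \cite{AGV}. Since $H^\alpha=G_\alpha\cap\overline{G_{-\alpha}}$, charges add under this isomorphism.

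A rational vector space with a grading as in \eqref{eq:frac} is a \textsl{fractional Hodge structure} of weight zero in the sense of Anderson \cite{An}. Morphisms are rational linear maps that preserve charges. The subobjects of $H(V)$ are its $\sigma$-stable Hodge substructures. A $\sigma$-invariant polarisation shows that $H(V)$ is semisimple and isomorphic to its dual. Moreover $H(-V)\cong H(V)$, by the substitution $x_j\mapsto e^{\pi iq_j}x_j$.

\begin{definition}\label{def:T}
$T(V)$ is the simple fractional Hodge substructure of $H(V)$ whose complexification contains $[dx]$.
\end{definition}

There is exactly one such substructure, because $H^{-\hat c/2}=\C[dx]$ is a line. Its complexification also contains $H^{\hat c/2}$, and $\hat c(V)$ is twice its largest charge. The smallest ordinary Hodge substructure containing $[dx]$ is $\sigma$-stable, so the definition agrees with the description in the introduction.

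\subsection{Quantum dimensions and algebraic cycles}

Let $n+m=2k$, $z=(x,y)$, $Y=\{W=0\}\subset\C^{2k}$ and $U=\C^{2k}\setminus Y$. Restriction gives a map from Borel-Moore homology,
\begin{equation}\label{eq:cl}
H^{\mathrm{BM}}_{2k}(Y,\Q)\cong H^{2k}(\C^{2k},U;\Q)\cong H^{2k-1}(U,\Q)\longrightarrow H(W).
\end{equation}
We write $\cl(Z)\in H(W)$ for the image of an algebraic $k$-cycle $Z$ on $Y$.

The Riemann-Roch transformation $\tau$ of \cite{BFM} is additive on coherent sheaves on $Y$ and takes values in the rational Chow groups of $Y$. Its $k$-dimensional component satisfies $\tau_k(\mathcal O_Z)=[Z]$ for a $k$-dimensional subscheme $Z$. As $\C^{2k}$ has trivial Todd class, the homology class of $\tau(\mathcal F)$ is the localised Chern character of a free resolution of $\mathcal F$ on $\C^{2k}$.

\begin{lemma}\label{lem:chern}
For a graded matrix factorisation $Q$ of $W$, the form $s_Q\,dz$ has charge $0$. Its image under $(\Omega_W)_0\cong H^0(W)$ equals $\kappa\cl(\tau_k(\coker E))$, where $\kappa\ne0$ depends only on $k$. For each $k$-dimensional subvariety $Z\subset Y$ there is a $Q$ for which this image is $\kappa\cl(Z)$.
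\end{lemma}

\begin{proof}
The forms $s_Q\,dz$ and $\str(dQ^{2k})$ have degree $k$, hence charge $0$. Modulo the Jacobian ideal, $s_Q$ is alternating in the order of the derivatives \cite[section 3.2]{PV}. So $\str(dQ^{2k})=(2k)!\,s_Q\,dz$ in $\Omega_W$.

On $U$ put $\varphi=E^{-1}dE$. From $J=WE^{-1}$ we get $dJ\wedge dE=dW\wedge\varphi-W\varphi^2$. Since $\tr\varphi^{2k}=0$, it follows that
\[
\str(dQ^{2k})=-2\tr\big((dJ\wedge dE)^k\big)=-2k\,(-W)^{k-1}\,dW\wedge\tr\varphi^{2k-1}.
\]
Up to a non-zero universal constant, $\tr\varphi^{2k-1}$ represents the degree $2k-1$ Chern character of the map $E$ from $U$ to the general linear group. Under the isomorphisms in \eqref{eq:cl}, this is the localised Chern character of the two-term resolution of $\coker E$. Thus $[\str(dQ^{2k})]$ is a non-zero universal multiple of the rational class $\cl(\tau_k(\coker E))$. It therefore lies in $G_0\cap\overline{G_0}=H^0$, which proves the second sentence.

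Given $Z$, the weighted leading forms of its ideal define a graded subscheme $Z_0\subset Y$. This is a flat limit of $Z$, so it has the same class. A high even syzygy of $\mathcal O_{Z_0}$ over $\C[z]/\langle W\rangle$ is a graded maximal Cohen-Macaulay module. By \cite{Ei}, it equals $\coker E$ for a graded matrix factorisation. In the Grothendieck group it differs from $\mathcal O_{Z_0}$ by a multiple of $\mathcal O_Y$. Finally $\cl(\tau_k(\mathcal O_Y))=0$, by the first part applied to $(E,J)=(W,1)$.
\end{proof}

Suppose now that $\hat c(V_1)=\hat c(V_2)=\hat c$. The \textsl{extreme component} of a class in $H(W)=H(V_1)\otimes H(-V_2)$ is its component in the line $H^{\hat c/2}(V_1)\otimes H^{-\hat c/2}(-V_2)$.

\begin{theorem}\label{thm:cycle}
Let $n+m=2k$ and $\hat c(V_1)=\hat c(V_2)$.
\begin{itemize}
\item[(a)] For a graded matrix factorisation $Q$ of $W$, one has $q_L(Q)\ne0$ if and only if $q_R(Q)\ne0$.
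\item[(b)] $V_1\oeq V_2$ if and only if $\cl(Z)$ has non-zero extreme component for some $k$-cycle $Z$ on $Y$.
\item[(c)] $T(V_1)\cong T(V_2)$ if and only if some rational class of charge $0$ in $H(W)$ has non-zero extreme component.
\end{itemize}
In particular, the implication ``$\Rightarrow$'' in \eqref{eq:crit} holds for all potentials.
\end{theorem}

\begin{proof}
The residue in $x$ detects exactly the piece of charge $\hat c/2$ in $\Omega_{V_1}$. As $s_Q\,dz$ has charge $0$, the quantum dimension $q_L(Q)$ is a constant. It is non-zero exactly if $s_Q\,dz$ has a non-zero component in $(\Omega_{V_1})_{\hat c/2}\otimes(\Omega_{V_2})_{-\hat c/2}$. By Lemma \ref{lem:chern}, this means that $\cl(\tau_k(\coker E))$ has non-zero extreme component. In the same way, $q_R(Q)$ detects the component of this class in $H^{-\hat c/2}\otimes H^{\hat c/2}$. The class is rational, so the two components are complex conjugates. This proves (a). Together with the last sentence of Lemma \ref{lem:chern} and linearity in $Z$, it also proves (b).

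By self-duality, $H(W)\cong\operatorname{Hom}_\Q(H(V_2),H(V_1))$. Rational classes of charge $0$ correspond to morphisms, and the extreme component is the restriction of the morphism to $H^{\hat c/2}(V_2)$. If this restriction is non-zero, the morphism maps the simple object $T(V_2)$ isomorphically onto $T(V_1)$. Conversely, an isomorphism $T(V_2)\to T(V_1)$ extends to $H(V_2)$ by semisimplicity. This proves (c). The last assertion follows from (b), (c) and Proposition \ref{prop:known}, since cycle classes have charge $0$ by Lemma \ref{lem:chern}.
\end{proof}

Recknagel and Weinreb suspected that marginal deformations generally destroy orbifold equivalence \cite[section 5]{RW}. This can now be proved.

\begin{corollary}
Up to graded changes of coordinates, every orbifold equivalence class contains only countably many potentials.
\end{corollary}

\begin{proof}
Fix $V_1$ and one of the countably many systems of weights. The potentials $V$ with these weights form a complex manifold, over which the $H(V)$ form a local system. Trivialise it over a small ball. If $V\oeq V_1$, then $[dx]\in H(V)_\C$ lies on one of countably many lines, namely the images of $H^{-\hat c/2}(V_1)$ under rational linear maps. Each line defines an analytic subset of the ball, and this subset is a countable union of connected submanifolds.

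Let the polynomial $\phi$ be a tangent vector at $V$ to one of these submanifolds. The derivative of $[dx]$ in the direction $\phi$ is $-[\phi\,dx]$, and it must be proportional to $[dx]$. By Theorem \ref{thm:steen}, $\phi$ vanishes in $\Jac(V)$. So $\phi$ is tangent to the orbit of $V$ under graded changes of coordinates. All orbits have the same dimension, because the Poincar\'e polynomial of $\Jac(V)$ depends only on the weights. Hence each submanifold lies in a single orbit.
\end{proof}

\subsection{Invertible polynomials}

We call a potential \textsl{invertible} if it has the form $V=\sum_{i=1}^n\prod_jx_j^{A_{ij}}$ with $\det A\ne0$, and has no term $x_ix_j$ with $i\ne j$. It is then a sum of chains and loops \cite{KS}. The entries of $\theta=(1,\dots,1)A^{-1}$ are the weights of the Berglund-H\"ubsch transpose of $V$, and they lie in $(0,\frac12]$. For an integer $a$ prime to their denominators put
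\[
c_V(a)=\sum_{i=1}^n\Big(\langle a\theta_i\rangle-\frac12\Big),
\]
where $\langle\cdot\rangle$ is the fractional part. Such sums are familiar from the description of Hodge classes on Fermat varieties \cite{Sh}.

\begin{proposition}\label{prop:inv}
Let $V_1,V_2$ be invertible, and let $M$ be a common denominator of all their $\theta_i$. Then $T(V_1)\cong T(V_2)$ if and only if
\begin{equation}\label{eq:num}
c_{V_1}(a)=c_{V_2}(a)\qquad\text{for all }a\in(\Z/M)^\times .
\end{equation}
\end{proposition}

\begin{proof}
Let $V$ be either potential. Its finite group of diagonal symmetries acts on $H(V)$ and preserves charges. For $t\in\Q^n$ with $b=tA\in\Z_{>0}^n$, put $\omega_t=\prod_jx_j^{b_j-1}dx$. This form has degree $\sum t_i$, and two such forms have the same character exactly if their indices agree modulo $\Z^n$. We have $dx=\omega_\theta$; call its character $\chi$.

Apply \eqref{eq:stokes} to the contraction of $\omega_t$ with $x_j\partial_j$. This gives $b_j[\omega_t]=\sum_iA_{ij}[\omega_{t+e_i}]$ for all $j$, that is,
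\[
[\omega_{t+e_i}]=t_i\,[\omega_t].
\]
The $\chi^a$-eigenspace $H_a\subset H(V)_\C$ is spanned by the $[\omega_t]$ with $t\equiv a\theta$. No entry of such a $t$ is an integer, so these classes are non-zero multiples of one another. Thus $H_1=\C[dx]$, and its Galois conjugates $H_a$ are lines. Choosing $t_i=\langle a\theta_i\rangle$ shows that the charge of $H_a$ is at most $c_V(a)$. Both numbers change sign under $a\mapsto-a$, so they are equal. The sum of the $H_a$ is graded and is the smallest subspace defined over $\Q$ that contains $[dx]$. Hence it is $T(V)_\C$.

An isomorphism $T(V_1)\to T(V_2)$ matches the lines $H_1$ of lowest charge. Being rational, it matches all the $H_a$, and \eqref{eq:num} follows. Conversely, let $K$ be the $M$-th cyclotomic field, and give the $a$-th factor of $K\otimes_\Q\C$ the charge $c_V(a)$. Then $K\cong T(V)\otimes_{\Q(\chi)}K$ is a sum of copies of $T(V)$. If \eqref{eq:num} holds, the simple objects $T(V_1)$ and $T(V_2)$ are therefore isomorphic.
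\end{proof}

\section{Classification, and some concrete results}

By Theorem \ref{thm:cycle}, we have to replace a Hodge class by an algebraic cycle with the same extreme component. For $\hat c<2$ we reduce this to the Lefschetz theorem on $(1,1)$-classes. The point is to show that the relevant homology of the Milnor fibre is supported on a subvariety of small dimension. The use of uniruledness for such purposes goes back to Conte and Murre \cite{CM}, and the stratification arguments are similar to those of Arapura \cite{Ar}.

\subsection{Supports of homology classes}

For a variety $Z$ let $h_i(Z)=W_{-i}H_i^{\mathrm{BM}}(Z,\Q)$ be the part of lowest weight. We use the following standard consequences of mixed Hodge theory; see \cite[section 7]{Ja}.
\begin{itemize}
\item[(H1)] $h_i(Z)$ is a polarisable pure Hodge structure. The K\"unneth formula holds, and $h(Z/G)=h(Z)^G$ for a finite group $G$. Both $h(\C)$ and $h(\C^\times)$ are spanned by the fundamental class.
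\item[(H2)] For closed $Z'\subset Z$, the sequence $h_i(Z')\to h_i(Z)\to h_i(Z\setminus Z')\to0$ is exact.
\item[(H3)] Proper surjective maps induce surjections on $h_i$.
\end{itemize}
These maps respect cycle classes. By semisimplicity, Hodge classes lift along each of the surjections.

Let $N(Z)$ be the sum over $j\ge0$ of the quotients of $h_{2j+1}(Z)$ by the classes that come from closed subsets of dimension at most $j+1$. By taking closures, preimages and products of supports, we obtain from (H1)--(H3):
\begin{itemize}
\item[(N1)] $N(Z')\to N(Z)\to N(Z\setminus Z')\to0$ is exact for closed $Z'\subset Z$.
\item[(N2)] Proper surjective maps induce surjections on $N$, and $N(Z/G)=N(Z)^G$.
\item[(N3)] If $h(S)$ is spanned by cycle classes, then $N(Z)\otimes h(S)\to N(Z\times S)$ is onto.
\end{itemize}
If $\dim Z\le2$, then $N(Z)=0$. Indeed, (N1) and (N2) reduce this to smooth projective $Z$, where it is the Lefschetz hyperplane theorem. Consequently $N$ is a birational invariant of threefolds. It also vanishes on all open subsets of $B\times\C^l$ when $\dim B\le2$.

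\begin{lemma}\label{lem:N}
One has $N(Z)=0$ in each of the following cases.
\begin{itemize}
\item[(a)] $Z\subset\C^4$ is the zero set of a non-zero polynomial, and for some positive rational weights every monomial of this polynomial has degree at most the sum of the weights.
\item[(b)] $Z\subset B\times\C^l$, with $\dim B\le2$, is defined by one equation of degree at most $2$ in the coordinates of $\C^l$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Scale the weights to integers $w_i$ without common factor. The closure $X$ of a component of $Z$ in $\PP=\PP(1,w_1,\dots,w_4)$ has degree less than $1+\sum w_i$. So $-(K_\PP+X)$ is ample. On the normalisation $X^\nu$, the pull-back of $K_\PP+X$ is $K_{X^\nu}$ plus an effective $\Q$-divisor \cite[section 4.1]{Ko}. A general complete intersection curve lies in the smooth locus of $X^\nu$, and it therefore has negative canonical degree. By \cite{MM}, $X$ is uniruled. Hence a dense open subset of $X$ is a finite image of an open subset of $B\times\C$ for some surface $B$. Now apply (N2) and birational invariance.

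(b) We use induction on $\dim B$ and on $l$. By (N1) and (N2) we may replace $B$ by a finite cover of a dense open subset, and so bring the equation into normal form. If its quadratic part has rank at most $1$, then $Z$ is a disjoint union of at most two products of $B$ with an affine space. Otherwise the equation is $vv'=g$, where $g$ does not involve the coordinates $v,v'$. The part $v\ne0$ is open in $B\times\C^{l-1}$. The part $v=0$ is $\{g=0\}\times\C$, to which induction applies.
\end{proof}

\begin{proposition}\label{prop:support}
Every potential in an even number of variables with $\hat c<2$ is orbifold equivalent to a potential $V$ with $N(F_V)=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:corank} and Kn\"orrer periodicity, we may assume that the potential has two or four variables, or that it is $V+z^2$ with $V\in\maxm^3$ in five variables. With two variables the Milnor fibre is a curve. With four variables we have $\sum q_i>1$, and Lemma \ref{lem:N}(a) applies.

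In the remaining case $q_1+\dots+q_5>\frac32$. Put $F=\{V+z^2=1\}$. Lemma \ref{lem:five} in the appendix shows that $V$ can be brought into one of three forms, which we treat in turn.

\medskip\noindent
\textsl{Case (a): $V=\sum_{i,j\le2}a_{ij}x_ix_j+2\sum_{i\le2}b_ix_i+c$, with $a=(a_{ij})$ symmetric and all coefficients in $\C[x_3,x_4,x_5]$.}

On the $(x_1,x_2)$-plane, the only derivatives of $V$ that can be non-zero are the binary quadratic forms $\sum_{i,j}\partial_la_{ij}(0)x_ix_j$ for $l=3,4,5$. They have no common zero outside the origin, so some linear combination of them is non-degenerate. As $a(0)=0$, this shows that $\det a\ne0$.

Let $\Delta=\det\left(\begin{smallmatrix}a&b\\ b^T&c\end{smallmatrix}\right)$ and $R=1-\Delta/\det a$. Then $R\neq0$, since $\Delta/\det a$ is homogeneous of degree $1$. By Lemma \ref{lem:N}(b) and (N1), it suffices to treat the part $F^\circ$ of $F$ over a dense open subset $B\subset\C^3$. For suitable $B$, completing squares turns its equation into
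\[
z^2+A_1u_1^2+A_2u_2^2=R,\qquad A_1A_2=\det a,
\]
where $A_1,A_2,R$ are units on $B$. Let $\widetilde B\to B$ be the cover with group $G=(\Z/2)^3$ obtained by adjoining square roots of $1/R$, $A_1/R$ and $A_2/R$. Then $F^\circ=(\widetilde B\times S)/G$, where $G$ acts on $S=\{s_0^2+s_1^2+s_2^2=1\}$ by sign changes.

The surface $S$ is $\PP^1\times\PP^1$ minus the diagonal. So $h(S)$ is spanned by the fundamental class and the class of a line. A single sign change fixes the first class and negates the second, because it exchanges the two rulings. Let $G'\subset G$ be the subgroup of even sign changes. By (N2) and (N3), $N(F^\circ)$ is a quotient of
\[
\big(N(\widetilde B)\otimes h(S)\big)^G\cong N(\widetilde B)^{G'}=N(\widetilde B/G').
\]
The threefold $\widetilde B/G'$ is birational to the hypersurface $w^2=\det a-\Delta$. Here $\Delta$ has degree $D=3-2q_1-2q_2$, and $\det a$ has degree $D-1$. Give $w$ the weight $D/2$. The hypothesis of Lemma \ref{lem:N}(a) is then $D/2\le q_3+q_4+q_5$, which holds because $\sum q_i>\frac32$. Hence $N(F)=0$.

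\medskip\noindent
\textsl{Case (b): $V=V'(x_1,x_3,x_5)+x_2^3+x_4^4$.}

The equivalence $E_6\oeq A_{11}$ of \cite{CRCR} and Kn\"orrer periodicity give $V+z^2\oeq V'+t^{12}$. This potential has four variables, and has been treated already.

\medskip\noindent
\textsl{Case (c): $V=x_2^3+x_1x_3^2+2bx_3+P$, with $b\in\C[x_4]$ and $P\in\C[x_1,x_4,x_5]$ of degree exactly $3$ in $x_5$.}

Since $q_2=\frac13$ and $q_3=\frac12(1-q_1)$, the condition $\sum q_i>\frac32$ reads
\begin{equation}\label{eq:wc}
\tfrac12q_1+q_4+q_5>\tfrac23 .
\end{equation}
Consider first $F\cap\{x_1=0\}$. Its part with $b\ne0$ is isomorphic to an open subset of $\C^4$. Its part with $b=0$ is the product of the $x_3$-line with $\{b=0,\ z^2+x_2^3+P(0,x_4,x_5)=1\}$. This set has dimension at most $2$ unless $b$ is the zero polynomial, in which case Lemma \ref{lem:N}(a) applies to it by \eqref{eq:wc}. So it remains to treat $F^\circ=F\cap\{x_1\ne0\}$.

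Let $\widetilde F\to F^\circ$ be the double cover $x_1=-u^2$, with involution $\iota:u\mapsto-u$. Put $v_\pm=z\pm u(x_3+b/x_1)$ and $p=P-b^2/x_1-1$. Then $\widetilde F$ has the equation
\[
v_+v_-+x_2^3+p=0 .
\]
Let $C$ be the threefold $\{x_2^3+p=0,\ u\neq0\}$ in the variables $u,x_2,x_4,x_5$. The divisor $v_+=0$ is $C\times\C$, and its complement is isomorphic to an open subset of $\C^5$. We obtain a surjection $\psi:N(C)\to N(\widetilde F)$.

The involution $\rho:z\mapsto-z$ acts as $-1$ on $N(\widetilde F)$, because $\widetilde F/\rho$ is open in $\C^5$. The composite $\iota\rho$ sends $v_\pm$ to $-v_\pm$, so $\iota\rho\,\psi=\psi\,\iota$. Thus $\iota\,\psi=-\psi\,\iota$. It follows that $N(F^\circ)=N(\widetilde F)^\iota$ is a quotient of the $(-1)$-eigenspace $N(C)^-$ of $\iota$.

Now $C$ is a family of plane cubics over the $(u,x_4)$-plane. Let $\Delta$ now denote the discriminant of $p$ as a cubic in $x_5$, and let $p_3$ be its leading coefficient. The terms of $\Delta$ have degree at most $4-6q_5$, and its part of lowest degree is $-27p_3^2\ne0$. As $\Delta$ is quadratic in the constant coefficient of $p$, the product $x_1^2\Delta$ is a polynomial. The quadratic and cubic covariants $f_2,f_3$ of $p$ satisfy Cayley's identity $f_3^2=4f_2^3-27\Delta p^2$. So $(s,t)=(f_2/x_2^2,\,f_3/x_2^3)$ defines an $\iota$-equivariant rational map from $C$ to
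\[
C'=\{t^2=4s^3-27\Delta\}.
\]
On the general fibre this is a non-constant map of genus one curves. Over a dense open subset of the plane, it is therefore a finite \'etale map between the two smooth projective families, and a rational cohomology isomorphism on every fibre. By the Leray spectral sequence, pull-back and push-forward are isomorphisms for the total spaces. They preserve the dimensions of supports, so $N(C)^-\cong N(C')^-$.

The involution $t\mapsto-t$ acts as $-1$ on $N(C')$, since its quotient is rational. Hence $N(C')^-$ is $N$ of the quotient of $C'$ by $(u,t)\mapsto(-u,-t)$. In the coordinates $s'=u^2s$ and $t'=u^3t$, this quotient is birational to
\[
t'^2=4s'^3+27x_1^3\Delta(x_1,x_4).
\]
Put $D=4+3q_1-6q_5$, and give $s'$ and $t'$ the weights $D/3$ and $D/2$. The hypothesis of Lemma \ref{lem:N}(a) is $D/6\le q_1+q_4$, which follows from \eqref{eq:wc}. Hence $N(F)=0$.
\end{proof}

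\subsection{The classification}

\begin{theorem}\label{thm:main}
Let $V_1$ and $V_2$ be potentials in $n$ and $m$ variables, with $\hat c(V_1)<2$. Then $V_1\oeq V_2$ if and only if $n+m$ is even and $T(V_1)\cong T(V_2)$.
\end{theorem}

\begin{proof}
Necessity is part of Theorem \ref{thm:cycle}. Assume that the two conditions hold, so that the potentials have the same central charge $\hat c$. If $\hat c=0$, both have corank zero and Kn\"orrer periodicity applies. So let $0<\hat c<2$.

The structure $H(z^2)$ is $\Q$ in charge $0$. We may therefore add a square to both potentials if necessary, and assume that $n$ and $m$ are even. By Proposition \ref{prop:support} and the invariance of $T$, we may also assume $N(F_i)=0$ for $F_i=F_{V_i}$. Put $n+m=2k$.

Choose a rational class $\xi\in H(W)$ of charge $0$ with non-zero extreme component. It is $\sigma$-invariant and of type $(k,k)$. Up to a Tate twist, \eqref{eq:cl} is a morphism of mixed Hodge structures. By the Wang sequence of $W:U\to\C^\times$, its image is $H(W)^\sigma$. This is pure, of the weight that corresponds to $h_{2k}(Y)$. So $\xi$ lifts to a Hodge class $\tilde\xi\in h_{2k}(Y)$.

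Put $Y_i=\{V_i=0\}$ and $Y^\circ=Y\setminus(Y_1\times Y_2)=\{V_1=V_2\ne0\}$. The weighted $\C^\times$-action gives a finite surjection $F_1\times F_2\times\C^\times\to Y^\circ$. Since $F_i$ is smooth and affine, $h_j(F_i)=0$ for $j<\dim F_i$. Hence the restriction of $\tilde\xi$ to $Y^\circ$ comes from a Hodge class in
\[
h_{2k}(F_1\times F_2\times\C^\times)=h_{n-1}(F_1)\otimes h_{m-1}(F_2)\otimes h_2(\C^\times).
\]

As $N(F_1)=0$, the space $h_{n-1}(F_1)$ is supported on a closed subset of dimension $n/2$. Let $Z_1$ be a smooth projective compactification of a resolution of that subset. By (H2) and (H3), $H^1(Z_1)\cong h_{n-1}(Z_1)$ maps onto $h_{n-1}(F_1)$. Define $Z_2$ in the same way. Our class lifts to a Hodge class in
\[
H^1(Z_1)\otimes H^1(Z_2)\subset H^2(Z_1\times Z_2).
\]
By the Lefschetz theorem on $(1,1)$-classes, this is the class of a divisor. All the maps involved respect cycle classes, so $\tilde\xi|_{Y^\circ}$ is the class of a $k$-cycle. Let $Z$ be the closure of that cycle in $Y$.

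By (H2), $\tilde\xi-[Z]$ comes from $h_{2k}(Y_1\times Y_2)$. We have
\[
H^{\mathrm{BM}}_*(Y_1\times Y_2)\cong H^*(\C^n,\C^n\setminus Y_1)\otimes H^*(\C^m,\C^m\setminus Y_2),
\]
and the map to $H(V_1)\otimes H(-V_2)$ is the tensor product of the two restriction maps. The monodromy of $V_1$ acts trivially on $H^*(\C^n,\C^n\setminus Y_1)$, because it is part of a $\C^\times$-action. Hence
\[
\xi-\cl(Z)\in H(V_1)^\sigma\otimes H(-V_2).
\]
Since $n$ is even, the charges in $H(V_1)^\sigma$ are integers, whereas $0<\hat c/2<1$. So $\cl(Z)$ has the same extreme component as $\xi$, and Theorem \ref{thm:cycle}(b) gives $V_1\oeq V_2$.
\end{proof}

The theorem can be stated in terms of abelian varieties. Let $0<\hat c(V)<2$, and add a square if necessary to make $n$ even. The simple object $T(V)$ has no $\sigma$-invariants, and its charges lie in $(-1,1)$. Up to a Tate twist, it is therefore $H^1$ of an abelian variety $\mathcal A(V)$, defined up to isogeny, on which $\sigma$ acts. \textsl{Two such potentials of the same parity are orbifold equivalent exactly if there is a $\sigma$-equivariant isogeny $\mathcal A(V_1)\to\mathcal A(V_2)$.} For $n=2$, $\mathcal A(V)$ is the smallest quotient of the Jacobian of the compactified Milnor fibre from which the differential $dx_1\wedge dx_2/dV$ is pulled back.

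\medskip
To go beyond $\hat c<2$, we use two statements from recent preprints, which we quote without reproving them.
\begin{itemize}
\item[(CM)] Every rational Hodge class on a complex abelian variety of CM type is algebraic \cite{O1}; see also Milne's report \cite{Mi}.
\item[(K3)] Every rational Hodge class on a product of complex projective K3 surfaces is algebraic \cite{O2}.
\end{itemize}

\begin{theorem}\label{thm:beyond}
The criterion \eqref{eq:crit} holds
\begin{itemize}
\item[(a)] for all pairs of invertible polynomials, given (CM);
\item[(b)] for all pairs of potentials with $\hat c=2$ and corank at most $4$, given (K3);
\item[(c)] for all pairs of potentials, if the Hodge conjecture is true.
\end{itemize}
\end{theorem}

\begin{proof}
Call a variety $Z$ \textsl{good} if all Hodge classes in all $h_{2j}(Z)$ are cycle classes. By (H1)--(H3), this property passes to open subsets, to images under proper surjections and to products with tori. It holds for a variety if it holds for all strata of a stratification. Thus varieties of dimension at most $3$ are good, and all varieties are good if the Hodge conjecture is true.

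Assume that $n+m=2k$ and $T(V_1)\cong T(V_2)$. The construction of $\tilde\xi\in h_{2k}(Y)$ above did not use the bound on $\hat c$. So $V_1\oeq V_2$ as soon as $Y$ is good, which proves (c).

(a) Stratify $Y$ by the coordinate tori of $\C^{2k}$. On each torus, $W$ is a combination of $s\ge0$ monomials with linearly independent exponents. After an isogeny of the torus and a rescaling, it becomes $u_1^d+\dots+u_s^d$ for some $d\ge3$. So each non-empty stratum is a torus, or a finite image of the product of a torus with an open subset of a Fermat variety. The cohomology of a Fermat variety is spanned by the images, under algebraic correspondences, of the cohomology of products of Fermat curves \cite{SK}. The Jacobians of these curves are of CM type. Hence (CM) implies that Fermat varieties are good, and then so is $Y$.

(b) We may assume $n=m=4$. The weights of each $V_i$ then sum to $1$, so the surface $(Y_i\setminus\{0\})/\C^\times$ is birational to a K3 surface \cite{Re}. As $\hat c/2$ is an integer, $T(V_i)$ consists of $\sigma$-invariants. Choose $\xi$ in $T(V_1)\otimes T(-V_2)$. Applying \eqref{eq:cl} to each factor, we can lift it to a Hodge class in $h_8(Y_1\times Y_2)$. A dense open subset of $Y_1\times Y_2$ is the product of $(\C^\times)^2$ with an open subset of a product of two K3 surfaces. Its complement is stratified by products of tori with varieties of dimension at most $3$. So (K3) implies that $Y_1\times Y_2$ is good, and $\xi$ is a cycle class.
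\end{proof}

\subsection{New examples}

By Proposition \ref{prop:inv}, two invertible polynomials with $n+m$ even and $\hat c<2$ are orbifold equivalent exactly if the finite condition \eqref{eq:num} holds. Given (CM), the same is true for every $\hat c$. The case $a=1$ of \eqref{eq:num} is the equality of central charges. The examples below need only Theorem \ref{thm:main}.

\begin{corollary}
\leavevmode
\begin{itemize}
\item[(1)] Two smooth ternary cubic forms are orbifold equivalent if and only if the elliptic curves they define are isogenous.
\item[(2)] The potentials $x^3y+y^4$ and $x^3+xy^4$ are Berglund-H\"ubsch transposes of each other, both with $\hat c=1$. They are not orbifold equivalent.
\item[(3)] The exceptional bimodal singularities $Q_{17}=x^3+xy^5+yz^2$ and $W_{17}=x^4+xy^5+z^2$ are orbifold equivalent. Their class also contains $x^{10}y+y^3+z^2$ and $xy^7+x^3y+z^2$.
\end{itemize}
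\end{corollary}

\begin{proof}
(1) Here $\hat c=1$, and $T(V)=H(V)^\sigma$ is $H^1$ of the cubic curve, with charges $\pm\frac12$.

(2) The vectors $\theta$ are $(\frac13,\frac16)$ and $(\frac14,\frac14)$. The values of $c_V(5)$ are $\frac12$ and $-\frac12$.

(3) Entries $\theta_i=\frac12$ do not contribute to $c_V$. The other entries are $(\frac15,\frac15)$ for $W_{17}$, and $(\frac1{10},\frac3{10})$ for the other three potentials. In both cases $c_V(\pm1)=\mp\frac35$ and $c_V(\pm3)=\pm\frac15$.
\end{proof}

Item (2) disproves the expectation in \cite[section 5]{RW} that transposed potentials are orbifold equivalent. Item (3) settles the case left open in \cite[section 4.2]{RW}.

The five pairs in \cite[Theorem 4.1]{RW} can now be checked by hand. In the following table, entries $\theta_i=\frac12$ are omitted.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|l|l|l}
pair & $\theta$ for $V_1$ & $\theta$ for $V_2$ & common values of $c_V(a)$\\ \hline
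$A_5$, $A_2\times A_2$ & $\frac16$ & $\frac13,\frac13$ & $-\frac13$ for $a=1$\\
$E_{13}$, $Z_{11}$ & $\frac15,\frac4{15}$ & $\frac13,\frac2{15}$ & $-\frac8{15},-\frac1{15},-\frac2{15},\frac4{15}$ for $a=1,2,4,7$\\
$Z_{13}$, $Q_{11}$ & $\frac13,\frac19$ & $\frac16,\frac5{18}$ & $-\frac59,\frac29,\frac19$ for $a=1,5,7$\\
$S_{11}$, $W_{13}$ & $\frac14,\frac3{16}$ & $\frac14,\frac3{16}$ & (same $\theta$)\\
chain, loop & $\frac1{10},\frac3{10}$ & $\frac1{10},\frac3{10}$ & (same $\theta$)
\end{tabular}
\end{center}

\section{Open problems and conjectures}

We conjecture that \eqref{eq:crit} holds for all potentials. By Theorem \ref{thm:beyond}(c), a counterexample would disprove the Hodge conjecture. By Theorem \ref{thm:cycle}(b), on the other hand, any proof has to produce algebraic cycles. The first cases not covered above have $\hat c=2$ and corank $5$ or $6$; they include general pairs of cubic fourfolds.

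Our arguments show that defects exist, but they give no bound on the rank. It would be interesting to know, for instance, how the smallest rank of an orbifold equivalence between two plane cubics depends on the smallest degree of an isogeny between them.

\appendix
\section{Appendix: potentials in five variables}

\begin{lemma}\label{lem:five}
Let $V\in\maxm^3$ be a potential in five variables with $\sum q_i>\frac32$. After a graded change of coordinates and a renumbering of the variables, one of the following holds.
\begin{itemize}
\item[(a)] $V$ has degree at most $2$ in $x_1,x_2$ jointly.
\item[(b)] $V=V'(x_1,x_3,x_5)+x_2^3+x_4^4$.
\item[(c)] $V=x_2^3+x_1x_3^2+2bx_3+P$, with $b\in\C[x_4]$ and $P\in\C[x_1,x_4,x_5]$ of degree exactly $3$ in $x_5$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that (a) fails in all graded coordinates. Put $\varepsilon_i=\frac13-q_i$, so that $\sum\varepsilon_i<\frac16$. The $x_i$-axis is not critical, so $V$ contains a monomial $x_i^lx_j$ with $l\ge2$, where $j=i$ is allowed. We call this a \textsl{pointer} of $x_i$. If $q_i>\frac14$ and $l\ge3$, then
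\begin{equation}\label{eq:star}
l=3,\qquad q_j<\tfrac14,\qquad\varepsilon_i+\varepsilon_j=2q_i-\tfrac13>\tfrac16 .
\end{equation}

\medskip\noindent
\textsl{Step 1: exactly one weight exceeds $\frac13$.}
Two such weights would give (a). So would four weights equal to $\frac13$, because a cubic form in four variables vanishes on a two-dimensional subspace. Suppose that no weight exceeds $\frac13$. Then all $\varepsilon_i\ge0$, and at least two weights are below $\frac13$. One of these, say $q_i$, exceeds $\frac14$. Its pointer has $l\ge3$, and \eqref{eq:star} gives a contradiction.

We may thus write $q_1=\frac13+\delta$ with $\delta>0$, and assume that the pointer of $x_1$ is $x_1^2x_5$. Then $q_5=\frac13-2\delta$, and
\begin{equation}\label{eq:A}
\varepsilon_2+\varepsilon_3+\varepsilon_4<\tfrac16-\delta,\qquad\varepsilon_2,\varepsilon_3,\varepsilon_4\ge0 .
\end{equation}

\medskip\noindent
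\textsl{Step 2: the other three weights.}
At most one weight equals $\frac13$. Otherwise a linear change removes the cube of one variable of that weight, and this variable together with $x_1$ gives (a).

Call $i\in\{2,3,4\}$ \textsl{light} if $q_i\le\frac14$ or $q_i=\frac29+\frac23\delta$. Since $\delta<\frac16$, a light index has $\varepsilon_i>\frac1{12}-\frac\delta2>0$. By \eqref{eq:A}, at most one index is light. Suppose that $i\in\{2,3,4\}$ is not light and $q_i<\frac13$. A pointer of $x_i$ with $l\ge3$ would have $j=5$ by \eqref{eq:star} and \eqref{eq:A}, and this would make $i$ light. So the pointer is $x_i^2x_1$, and $q_i=\frac13-\frac\delta2$. There cannot be two such indices, because a linear change of the two variables would remove one of the two pointers.

After renumbering, we therefore have $q_2=\frac13$ and $q_3=\frac13-\frac\delta2$, while $4$ is light and $q_4\ne q_3$. Now \eqref{eq:A} gives the first of the inequalities
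\begin{equation}\label{eq:B}
q_4>\tfrac16+\tfrac32\delta,\qquad\delta<\tfrac1{15},
\end{equation}
and the second follows because $4$ is light.

\medskip\noindent
\textsl{Step 3: the pointers of $x_5$ and $x_4$.}
Consider a pointer $x_5^lx_j$. If $l=2$, then $q_j=\frac13+4\delta$, which is impossible. If $l\ge4$, then $q_j\le8\delta-\frac13$, which by \eqref{eq:B} is smaller than all five weights. So $l=3$ and $q_j=6\delta$. The case $j=1$ is excluded by \eqref{eq:B}. This leaves
\begin{equation}\label{eq:C}
\delta\in\{\tfrac1{18},\tfrac2{39},\tfrac1{24}\}\qquad\text{or}\qquad q_4=6\delta .
\end{equation}
In all these cases $\delta>\frac1{27}$, in the last one by \eqref{eq:B}. Hence $q_4>\frac29$, again by \eqref{eq:B}.

Consider a pointer $x_4^lx_j$. If $l=2$, then $j=1$ and $q_4=q_3$, which has been excluded. If $l\ge4$, then $q_j<\frac19$, which is impossible. So $l=3$ and $q_j<\frac13$. For $j=3,4,5$ respectively, using \eqref{eq:B}, we find
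\[
q_4=\tfrac29+\tfrac\delta6\ \text{ with }\delta<\tfrac1{24},\qquad
q_4=\tfrac14\ \text{ with }\delta<\tfrac1{18},\qquad
q_4=\tfrac29+\tfrac23\delta .
\]
Together with \eqref{eq:C}, this leaves five systems of weights:
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c|l}
 & $\delta$ & $(q_1,\dots,q_5)$\\ \hline
(i) & $\frac1{18}$ & $(42,36,33,28,24)/108$\\
(ii) & $\frac2{39}$ & $(15,13,12,10,9)/39$\\
(iii) & $\frac2{39}$ & $(\frac5{13},\frac13,\frac4{13},\frac14,\frac3{13})$\\
(iv) & $\frac1{24}$ & $(\frac38,\frac13,\frac5{16},\frac14,\frac14)$\\
(v) & $\frac4{105}$ & $(\frac{13}{35},\frac13,\frac{11}{35},\frac8{35},\frac9{35})$
\end{tabular}
\end{center}

\medskip\noindent
\textsl{Step 4: the potentials.}
In (i) and (ii), no monomial in $x_1,x_4$ alone has degree $1$, $1-q_2$ or $1-q_3$. Indeed, the numerators of the degrees of such monomials are multiples of $14$ and of $5$ respectively. So $\partial_5V$ is the only derivative that can be non-zero on the $(x_1,x_4)$-plane, and the critical point is not isolated. These two systems do not occur.

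In the other cases we list the monomials of degree $1$. A monomial that is the only possible pointer of some variable must occur, and we rescale the variables to make these coefficients $1$. In (iii), the only monomials involving $x_2$ or $x_4$ are $x_2^3$ and $x_4^4$, which gives (b). In (iv),
\[
V=x_2^3+x_1x_3^2+x_1^2\,\ell(x_4,x_5)+f(x_4,x_5),
\]
with $\ell$ linear and $f$ a quartic form. A repeated factor of $f$ would give a critical line. So we can arrange that $x_4$ is a simple factor of $f$, which gives (c) with $b=0$. In (v),
\[
V=x_2^3+x_1x_3^2+x_3x_4^3+x_4x_5^3+x_1^2x_5,
\]
which again has the form (c).
\end{proof}

\end{document}
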